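\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fu}{\mathfrak u}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\begin{flushleft}
{\Large\bf Weyl's law for ordinary differential operators}\\[1.5mm]
{\Large\bf with algebraic coefficients}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent\textbf{Abstract:}
We count the eigenvalues of selfadjoint ordinary differential operators of any order whose coefficients are polynomials or, more generally, semialgebraic functions. We assume neither global ellipticity nor semiboundedness, and we put no restriction on singular points, turning points or deficiency indices.

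The number of eigenvalues in an arbitrary interval equals the area of a semialgebraic plane region, up to a bounded error. For polynomial coefficients the bound depends only on the order and the degrees. We deduce that, whenever the counting function is finite, it has the form $P(\lambda^{1/k})+Q(\lambda^{1/k})\log\lambda+{\rm O}(1)$ with polynomials $P$ and $Q$. In particular, no operator of this kind has the ordinates of the zeros of the Riemann zeta function as its spectrum.}

\section{Introduction}

A polynomial Hamiltonian with one degree of freedom is a formally symmetric differential expression
\begin{equation}\label{L}
 L=\sum_{j=0}^{\ell}a_j(x)D^j,\qquad D=-i\frac{d}{dx},\quad \ell\geq1,
\end{equation}
with polynomials $a_j$. More generally, let the $a_j$ be smooth $d\times d$ matrix functions on a finite union $J$ of open intervals, with $a_\ell$ invertible. For a polynomial Hamiltonian we take $J=\{a_\ell\neq0\}$. A \emph{realisation} of $L$ is a selfadjoint operator $T$ in $L^2(J;\C^d)$ which extends the action of $L$ on $C_c^\infty(J;\C^d)$. We write $N_T(\alpha,\beta)\in\mathbb N_0\cup\{\infty\}$ for the rank of its spectral projection onto $(\alpha,\beta)$.

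Suppose that $T$ has no essential spectrum in $[\alpha,\infty)$. Does $N_T(\alpha,\lambda)$ obey an asymptotic law as $\lambda\to\infty$, and which laws can occur?

The answer is known under structural hypotheses.
\begin{itemize}
\item If the symbol is globally elliptic or multi-quasi-elliptic, the leading term is a phase space area, see \cite{HR,BBR}.
\item For second order equations, and for higher order equations whose characteristic roots are well separated, one can use asymptotic integration, see \cite{KS}. This includes many problems in the limit circle case, see \cite{AF}.
\end{itemize}
For Schr\"odinger operators with nonnegative polynomial potentials there are, in addition, the estimates of C.~Fefferman and D.H.~Phong \cite{F}. They are uniform in the coefficients and hold up to multiplicative constants. Non-classical formulas for Schr\"odinger operators with polynomial fields are studied in \cite{BL}.

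A general polynomial Hamiltonian satisfies none of these hypotheses. Its energy curves may be unbounded, its characteristic roots may coalesce, and its leading coefficient may vanish. Many Hamiltonians used in quantum optics have several selfadjoint extensions, see \cite{FSBL}. Such degenerate operators have been treated case by case. A recent example is $D(x^2-1)D-4\pi^2x^2$. For a distinguished realisation, A.~Connes and H.~Moscovici \cite{CM} predicted
\begin{equation}\label{CMlaw}
 N_T(0,\lambda)=\frac{2\sqrt\lambda}{\pi}\Big(\log\frac{\sqrt\lambda}{2\pi}-1+2\log2\Big)+{\rm O}(1).
\end{equation}
This was proved by K.~Taira, M.~Willems and M.~Wrochna \cite{TWW}, who also point out that there is no general theory of degenerate Weyl laws. To our knowledge, even the existence of a leading term has not been established for arbitrary polynomial Hamiltonians.

In this paper we show that a law of the shape \eqref{CMlaw}, with a bounded remainder, always holds. We derive it from a counting formula which is uniform in all parameters.

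By a \emph{semialgebraic family} $(L_t)_{t\in\R^m}$ we mean expressions \eqref{L} whose coefficients $a_j(t,x)$ are semialgebraic $d\times d$ matrix functions on a semialgebraic set $\Omega\subseteq\R^m\times\R$. For each $t$ we require that the fibre $\Omega_t$ is open, and that on $\Omega_t$ the $a_j(t,\cdot)$ are smooth, $a_\ell(t,\cdot)$ is invertible and $L_t$ is formally symmetric.

\begin{theorem}\label{T1}
Let $(L_t)$ be a semialgebraic family. There exist a real semialgebraic function $f(t,\lambda,x)$ and a constant $C$ with the following property. For every $t$, every realisation $T$ of $L_t$, and all real $\alpha<\beta$, the quantities
\[
 N_T(\alpha,\beta)\qquad\text{and}\qquad
 \int_{\Omega_t}\big|f(t,\beta,x)-f(t,\alpha,x)\big|\,dx
\]
are either both infinite, or both finite and differ by at most $C$.
\end{theorem}

\begin{remark}
All polynomial Hamiltonians of given order and bounded degree form one semialgebraic family, with the coefficients of the $a_j$ as parameters. For them, $C$ depends on the order and the degree only. Every selfadjoint extension of the operator defined on the Schwartz space is a realisation.
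\end{remark}

\begin{remark}
A semialgebraic function $h\geq0$ on $\R$ is integrable if and only if $|x-c|h(x)\to0$ at every $c\in\R$ and $|x|h(x)\to0$ at infinity. Hence the essential spectrum of $T$ is a finite union of intervals and points, and it depends semialgebraically on $t$.
\end{remark}

Our second theorem describes the count along an arbitrary semialgebraic curve of operators and intervals. It covers high energies, accumulation at a threshold of the essential spectrum, and semiclassical or strong coupling limits.

\begin{theorem}\label{T2}
Let $(L_t)_{t\in\R}$ be a semialgebraic family, and let $\alpha(t)<\beta(t)$ be semialgebraic. Assume that, for all large $t$, $T_t$ is a realisation of $L_t$ with $N_{T_t}(\alpha(t),\beta(t))<\infty$. Then there exist $k\in\mathbb N$ and real polynomials $P,Q$ such that
\[
 N_{T_t}(\alpha(t),\beta(t))=P(t^{1/k})+Q(t^{1/k})\log t+{\rm O}(1),\qquad t\to\infty.
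\]
In particular, the following holds for every realisation $T$ of a single expression \eqref{L} with semialgebraic coefficients.
\begin{itemize}
\item[$(i)$] If $T$ has no essential spectrum in $[\alpha,\infty)$, then
\[
 N_T(\alpha,\lambda)=P(\lambda^{1/k})+Q(\lambda^{1/k})\log\lambda+{\rm O}(1),\qquad\lambda\to\infty,
\]
with $k,P,Q$ independent of the realisation.
\item[$(ii)$] If the spectrum of $T$ is discrete, then $N_T(-\lambda,\lambda)$ is asymptotically equal to $c\lambda^\rho$ or to $c\lambda^\rho\log\lambda$, where $c>0$ and $\rho\geq1/\ell$ is rational.
\end{itemize}
\end{theorem}

\begin{remark}
Since the count is an integer, the remainder cannot be improved to ${\rm o}(1)$. The logarithm is needed by \eqref{CMlaw}. It may also appear alone: the negative eigenvalues of $D^2-cx^{-2}$ on $(0,1)$, with $c>1/4$, are asymptotically a geometric sequence, cf.\ \cite{C}.

The proof constructs $f$ by finitely many semialgebraic operations and differentiations. We do not claim a closed formula for $f$, $P$ or $Q$. The classical phase space area gives a wrong answer in general, see Remark~\ref{R}.
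\end{remark}

\begin{remark}
Operators built from $x$ and $D$ have repeatedly been proposed as models for the zeros of the zeta function, e.g.\ in \cite{BK,CM}. The number of zeros with ordinate $\gamma\in(0,t)$ is $\frac t{2\pi}\log\frac t{2\pi e}+S(t)+{\rm O}(1)$ when $t$ is not an ordinate. By an unconditional theorem of A.~Selberg \cite{S}, the function $S$ is bounded neither above nor below. On the other hand, every function $P(t^{1/k})+Q(t^{1/k})\log t$ is eventually monotone. So no count as in Theorem~\ref{T2} agrees with the number of zeros up to ${\rm O}(1)$. In particular, neither the numbers $\gamma$ nor the numbers $\frac14+\gamma^2$, taken with multiplicity, form the positive spectrum of a realisation of an expression with semialgebraic coefficients.
\end{remark}

For the proof we write $Lu=\lambda u$ as a first order system which preserves a Hermitian form. By matrix oscillation theory, cf.\ \cite{GL} and \cite[Chapter~10]{A}, eigenvalues are counted by the rotation of its fundamental solution. Semialgebraic changes of frame alter the rotation by a bounded amount, however large they are.

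The main step is Lemma~\ref{red}. It provides a frame in which the system splits, up to an error that is uniformly bounded in $L^1$, into blocks whose rotation can be read off. Two classical devices enter. One is an analogue for norms of the lattice saturation of R.~G\'erard and A.H.M.~Levelt \cite{GeL}. The other is successive block diagonalisation, cf.\ \cite{W}. Reductions of systems with parameters near turning points go back to \cite{IS}; see \cite{BM,K} for the formal theory. We do not use those results, since we need estimates that are uniform over a whole family and frames that respect the Hermitian form. Theorem~\ref{T2} follows from Theorem~\ref{T1} and the preparation theorem of J.-M.~Lion and J.-P.~Rolin \cite{LR}.

\section{Proof of Theorem 1}

We use the basic facts of semialgebraic geometry, cf.\ \cite{D}: quantifier elimination, cell decomposition, the monotonicity theorem, semialgebraic choice, and Puiseux expansion in one variable.

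In this section a \emph{family} is a semialgebraic scalar or matrix function on a semialgebraic set $\Omega\subseteq\R^m\times\R$. A prime denotes $\partial_x$. For families, the constants in $\lesssim$ and ${\rm O}(\cdot)$ are independent of $(t,x)$.

An \emph{exceptional set} is a semialgebraic set $Z\subseteq\R^m\times\R$ whose fibres $Z_t$ are finite and nonempty. Their cardinality is then bounded. We allow ourselves, finitely often, to delete an exceptional set from $\Omega$ and to partition $\Omega$ into finitely many semialgebraic pieces. The boundary points of the fibres of all pieces are always included in the deleted set. Thus we may assume that each fibre is open with boundedly many components, and that finitely many given real families are $C^1$, monotone and of constant sign on each component.

\subsubsection*{\underline{Step 1:} Semialgebraic estimates}

A \emph{scale} is a function $\omega(t,x)=1/\dist(x,Z_t)$ with an exceptional set $Z$. The maximum of two scales is a scale. A family $E$ is \emph{negligible} if
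\[
 \sup_t\int_{\Omega_t}\|E(t,x)\|\,dx<\infty .
\]

\begin{lemma}\label{sa}
\begin{itemize}
\item[$(i)$] For every family $F$ there is a scale $\omega$ with $\|F'\|\lesssim\omega\|F\|$.
\item[$(ii)$] If $F$ is bounded, then $F'$ is negligible.
\item[$(iii)$] Let $\Omega_t=(a(t),b(t))\subseteq(0,\infty)$. Let $h\geq0$ be negligible, and let $xh$ be nonincreasing in $x$. Then there is $\eta>0$ with $xh\lesssim(a/x)^\eta$ for $x\geq3a$. In particular, $h=0$ where $a=0$.
\end{itemize}
\end{lemma}

\begin{proof}
For $(i)$ we may assume that $F$ is real, scalar and nowhere zero. Put $h=|F'/F|$. Choose $Z$ such that on each component $F'/F$ has constant sign and $h$ is monotone, and let $\omega$ be its scale. If $h/\omega>u>0$ at $(t,x)$, then $x\pm u/h(t,x)$ lie in the component of $x$. Between $x$ and one of these two points, $\log|F|$ changes by at least $u$. So the largest of the two quotients $F(t,x\pm u/h)/F(t,x)$ and their reciprocals is at least $e^u$. Let $\Phi(u)$ be the infimum of this largest value over all $(t,x)$ with $h/\omega>u$. If $h/\omega$ were unbounded, $\Phi$ would be a finite semialgebraic function on $(0,\infty)$ with $\Phi(u)\geq e^u$, which is impossible.

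Item $(ii)$ holds because the real and imaginary parts of the entries of $F(t,\cdot)$ have boundedly many intervals of monotonicity.

For $(iii)$ let $\Phi(u)$ be the supremum of $xh$ over all $(t,x)\in\Omega$ with $x\geq ua(t)$, and $0$ if there are none. For such points and $u>1$,
\[
 xh(t,x)\log u\leq\int_{x/u}^xh\lesssim1 .
\]
Thus $\Phi$ is semialgebraic, nonincreasing, and tends to zero. It follows that $\Phi(u)\lesssim u^{-\eta}$ for $u\geq3$, with some $\eta>0$.
\end{proof}

\subsubsection*{\underline{Step 2:} The rotation of a system}

Let $\Sigma$ be a signature matrix of size $n$, i.e.\ a diagonal matrix with entries $\pm1$. Put
\[
 U(\Sigma)=\{Y:Y^*\Sigma Y=\Sigma\},\qquad \fu(\Sigma)=\{i\Sigma H:H=H^*\}.
\]
A \emph{frame change} is a matrix $g$ with $g^*\tilde\Sigma g=\Sigma$ for some signature matrix $\tilde\Sigma$. It is a permutation matrix times an element of $U(\Sigma)$, and $\|g^{-1}\|=\|g\|$. Any invertible $g(x)$ transforms the system $y'=Ay$ into the system with matrix
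\[
 g[A]=gAg^{-1}+g'g^{-1}.
\]
If $g$ is a frame change and $A\in\fu(\Sigma)$, then $g[A]\in\fu(\tilde\Sigma)$. We keep writing $\Sigma$ for the current signature matrix. We say that $B$ has \emph{hyperbolic form} if
\[
 \Sigma=\begin{pmatrix}I&0\\0&-I\end{pmatrix},\qquad
 B=\begin{pmatrix}K&M\\M&K\end{pmatrix},\qquad K^*=-K,\quad M\geq0 .
\]
The spectrum of $B\in\fu(\Sigma)$ is invariant under $z\mapsto-\bar z$. Sets with this invariance will be called \emph{symmetric}.

\begin{lemma}\label{la}
There are constants $C,p$, depending only on $n$, with the following property. Let $B\in\fu(\Sigma)$ and $\gamma>0$. In each of the following two cases there is a frame change $g$ as stated, with $\|g\|\leq C(1+\|B\|/\gamma)^p$.
\begin{itemize}
\item[$(i)$] If the spectrum of $B$ consists of two symmetric parts at distance at least $\gamma$, then $gBg^{-1}=B_1\oplus B_2$, where $B_1,B_2$ have these parts as their spectra.
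\item[$(ii)$] If $|\RE z|\geq\gamma$ for all eigenvalues $z$, then $gBg^{-1}$ has hyperbolic form.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $\|B\|\leq1$ and $\gamma\leq1$. Root spaces for $z$ and $w$ are orthogonal with respect to $[y,\tilde y]=\langle\Sigma y,\tilde y\rangle$ unless $z+\bar w=0$. By Cramer's rule for the resolvent, the Riesz projections used below are bounded by a constant times a power of $1/\gamma$.

In case $(i)$ let $\Pi$ be one of the two Riesz projections. For $y\in\ran\Pi$ we have $[y,\Pi\Sigma y]=\|y\|^2$. So the eigenvalues of the form on $\ran\Pi$ have modulus at least $1/\|\Pi\|$. Hence $\ran\Pi$ has a $[\cdot,\cdot]$-orthogonal basis of vectors with $[y,y]=\pm1$ and $\|y\|^2\leq\|\Pi\|$. Take the two bases as the columns of $g^{-1}$.

In case $(ii)$ let $\Pi_\pm$ belong to the half-planes $\pm\RE z>0$. Their ranges are neutral and complementary, so both have dimension $n/2$. On $\ran\Pi_+$ use the inner product with squared norm $\int_0^\infty\|e^{-sB}y\|^2ds$. For this inner product $B$ is accretive. The squared norm is at least $\frac12\|y\|^2$. By Schur triangularisation it is at most a constant times a power of $1/\gamma$ times $\|y\|^2$.

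Let $(e_j)$ be an orthonormal basis for this inner product, and let $(e_j^\sharp)$ be its Euclidean dual basis in $\ran\Pi_+$. The vectors $\tilde e_j=\Pi_-\Sigma e_j^\sharp$ satisfy $[e_i,\tilde e_j]=\delta_{ij}$. In the basis $(e_j),(\tilde e_j)$ the matrix of $B$ is therefore $(K+M)\oplus(K-M)$ with $K^*=-K$ and $M\geq0$. Take $(e_j\pm\tilde e_j)/\sqrt2$ as the columns of $g^{-1}$.
\end{proof}

We decompose vectors and matrices according to the eigenspaces of $\Sigma$. For $Y\in U(\Sigma)$ the blocks $Y_{++}$ and $Y_{--}$ are invertible, and $Y_{\pm\pm}^{-1}Y_{\pm\mp}$ and $Y_{\mp\pm}Y_{\pm\pm}^{-1}$ are strict contractions. For a continuous path $Y$ in $U(\Sigma)$, let $\rot Y$ be the increment of
\[
 \frac1{2\pi}\big(\arg\det Y_{++}-\arg\det Y_{--}\big)
\]
along the path. For continuous $A:[a,b]\to\fu(\Sigma)$, let $\rot(A;a,b)$ be the rotation of the solution of $Y'=AY$, $Y(a)=I$. Finally, for $B\in\fu(\Sigma)$ put
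\[
 r(B)=\frac1{2\pi}\sum_{\xi\in\R}\xi\cdot\operatorname{sig}\ker(B-i\xi)^n,
\]
where sig is the number of positive squares minus the number of negative squares of $[\cdot,\cdot]$. The function $r$ is semialgebraic, additive over direct sums, and invariant under frame changes.

We shall also use the Potapov--Ginzburg transform. Define
\[
 P_1y=(y_+,(Yy)_-),\qquad P_2y=((Yy)_+,y_-),\qquad\mathcal U(Y)=P_2P_1^{-1}.
\]
The matrix $\mathcal U(Y)$ is unitary, its determinant is $\det Y_{++}/\det Y_{--}$, and
\begin{equation}\label{ker}
 \dim\ker(\mathcal U(Y)-I)=\dim\ker(Y-I).
\end{equation}
Along a path with $\dot Y=i\Sigma HY$ we have
$P_1^*\mathcal U^*\dot{\mathcal U}P_1=P_2^*\dot P_2-P_1^*\dot P_1=Y^*\Sigma\dot Y$. Hence
\begin{equation}\label{dU}
 \mathcal U^*\dot{\mathcal U}=iR^*HR,\qquad R=YP_1^{-1},\quad\|R\|\leq\sqrt2 .
\end{equation}
If $Y_\lambda$ solves $Y'=i\Sigma(H+\lambda W)Y$, $Y(a)=I$, then variation of constants gives
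\begin{equation}\label{dY}
 \partial_\lambda Y_\lambda(b)=i\Sigma\tilde HY_\lambda(b),\qquad
 Y_\lambda(b)^*\tilde HY_\lambda(b)=\int_a^bY_\lambda^*WY_\lambda\,dx .
\end{equation}
By homotopy invariance, the rotation of the path $\lambda\mapsto Y_\lambda(b)$ is the increment of $\rot(i\Sigma(H+\lambda W);a,b)$.

\begin{lemma}\label{ro}
The following statements hold with constants depending only on $n$.
\begin{itemize}
\item[$(i)$] $\rot(Y\tilde Y)=\rot Y+\rot\tilde Y+{\rm O}(1)$.
\item[$(ii)$] $|\rot(A;a,b)|\leq\frac n\pi\int_a^b\|A\|$, and $\rot(i\Sigma H;a,b)$ is nondecreasing in $H$.
\item[$(iii)$] If $B(x)$ has hyperbolic form for all $x$, and $E(x)\in\fu(\Sigma)$, then $|\rot(B+E;a,b)|\lesssim1+\int_a^b\|E\|$.
\item[$(iv)$] If $B$ is constant, then $\rot(B;a,b)=(b-a)r(B)+{\rm O}(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Along any path of strict contractions $X$, the argument of $\det(I+X)$ changes by at most $n\pi$. Now $(i)$ follows from
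\[
 (Y\tilde Y)_{++}=Y_{++}\big(I+Y_{++}^{-1}Y_{+-}\tilde Y_{-+}\tilde Y_{++}^{-1}\big)\tilde Y_{++}
\]
and the analogous identity for the other block. In particular, $\rot(A;a,b)$ is additive in the interval and invariant under constant frame changes, each up to ${\rm O}(1)$. Item $(ii)$ follows by taking traces in \eqref{dU} and using \eqref{dY}.

In $(iii)$ we may subdivide and assume $\int_a^b\|E\|\leq1/5$. Consider the matrix solution with $y_+(a)=y_-(a)=I$. Put $u=y_++y_-$ and $X=(y_+-y_-)u^{-1}$. Then $X(a)=0$ and
\[
 \big\|X'-(K-M)X+X(K+M)\big\|\leq(1+\|X\|)^2\|E\| .
\]
Since $M\geq0$, the evolution of $X'=(K-M)X-X(K+M)$ is contractive. Therefore $\|X\|\leq9/20$ as long as $\|X\|\leq1/2$. During this time $u$ solves a linear equation with bounded coefficients and stays invertible. So $\|X\|\leq1/2$ on $[a,b]$. The claim follows from
\[
 Y_{\pm\pm}(I+Y_{\pm\pm}^{-1}Y_{\pm\mp})=y_\pm=\tfrac12(I\pm X)u .
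\]

For $(iv)$, Lemma~\ref{la} reduces $B$ to a direct sum of a block of hyperbolic form and of blocks $i\xi+N$ with nilpotent $N$. The first contributes ${\rm O}(1)$ by $(iii)$. The entries of $e^{xN}$ are polynomials of degree less than $n$, so this path has bounded rotation. The scalar factors $e^{i\xi x}$ contribute $(b-a)r(B)$.
\end{proof}

We record three consequences. First, reversing the direction of the independent variable changes the sign of the rotation, up to ${\rm O}(1)$.

Second, let $g$ be a family of frame changes. Up to a permutation it lies in $U(\Sigma)$. Outside an exceptional set, the real and imaginary parts of $\det g_{\pm\pm}$ have locally constant sign. Hence
\begin{equation}\label{gauge}
 \rot(g[A];a,b)=\rot(A;a,b)+{\rm O}(1)
\end{equation}
on all intervals which avoid this set.

Third, if $A=\bigoplus_jA_j+E\in\fu(\Sigma)$ with $A_j\in\fu(\Sigma_j)$ and $\|E\|\leq e$, then monotonicity gives
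\begin{equation}\label{sand}
 \sum_j\rot(A_j-ie\Sigma_j;a,b)\leq\rot(A;a,b)\leq\sum_j\rot(A_j+ie\Sigma_j;a,b).
\end{equation}

\subsubsection*{\underline{Step 3:} Elementary systems}

The point of the next lemma is that its constant does not deteriorate when eigenvalues of $B$ collide or approach the imaginary axis.

\begin{lemma}\label{pc}
Let $B\in\fu(\Sigma)$ be constant, and let $E:[a,b]\to\fu(\Sigma)$ be continuous, where $a\geq1$. Assume $\|B\|\leq C_0$ and $\|E(s)\|\leq C_0\exp(-\eta s)$ with $\eta>0$. Then
\[
 \rot(B+E;a,b)=(b-a)r(B)+{\rm O}(1),
\]
with a constant depending only on $n,C_0,\eta$.
\end{lemma}

\begin{proof}
Put $s_1=a$, and suppose $s_j$ is given. Among the numbers $2^{-k}/s_j$ with $1\leq k\leq n+1$ there is one, say $\gamma$, such that no eigenvalue $z$ of $B$ has $\gamma<|\RE z|\leq2\gamma$. By Lemma~\ref{la}, a constant frame change whose norm is polynomially bounded in $s_j$ transforms $B$ into $B_1\oplus B_2$. Here $B_2$ has hyperbolic form, and $B_1$ carries the eigenvalues with $|\RE z|\leq\gamma$. Either block may be absent.

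Let $\delta$ be the largest value of $|\RE z|$ on the spectrum of $B_1$, and put $s_{j+1}=2/\delta>s_j$. If $\delta=0$ or $B_1$ is absent, put $s_{j+1}=\infty$ and stop. At the next stage $\gamma<\delta$, so the size of $B_1$ drops. Hence at most $n+1$ of the intervals $[s_j,s_{j+1}]$ cover $[a,b]$, and it suffices to treat the part of $[a,b]$ in one of them.

There, the matrices $\exp(\pm(s-s_j)B_1)$ are polynomially bounded in $s$, by Schur triangularisation and $\delta s\leq2$. In the new frame write the fundamental solution as $(\exp((s-s_j)B_1)\oplus I)\tilde Y$. Then
\[
 \tilde Y'=\big((0\oplus B_2)+\tilde E\big)\tilde Y,\qquad\|\tilde E(s)\|\lesssim s^{q}\exp(-\eta s),
\]
with $q$ depending only on $n$. By \eqref{sand} and Lemma~\ref{ro}$(ii),(iii)$ we get $\rot\tilde Y={\rm O}(1)$. Since $r(B_1)=r(B)$, Lemma~\ref{ro}$(i),(iv)$ completes the proof.
\end{proof}

We call a family $A$ in $\fu(\Sigma)$ \emph{elementary} if $A=i\varphi I+B$ with a real family $\varphi$, where either $B$ has hyperbolic form, or $\|B\|\lesssim\omega$ for some scale $\omega$.

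\begin{lemma}\label{el}
Let $A$ be elementary and let $e\geq0$ be negligible. There are a real family $f$ and an exceptional set $Z$ such that
\[
 \rot(A+E;x_1,x_2)=\int_{x_1}^{x_2}f\,dx+{\rm O}(1),
\]
uniformly in $t$, in $[x_1,x_2]\subseteq\Omega_t\setminus Z_t$, and in continuous $\fu(\Sigma)$-valued $E$ with $\|E\|\leq e$.
\end{lemma}

\begin{proof}
The scalar part contributes exactly $\frac{\tr\Sigma}{2\pi}\int\varphi$, so let $\varphi=0$. If $B$ has hyperbolic form, Lemma~\ref{ro}$(iii)$ allows us to take $f=0$.

Let $\|B\|\lesssim\omega$. After a partition and a substitution $x\mapsto\pm(x-c(t))$, we have $x>0$ and $\omega=1/x$. The family $h=\|(xB)'\|+e$ is negligible by Lemma~\ref{sa}$(ii)$. After a further partition, $\Omega_t=(a(t),b(t))$ and $xh$ is monotone in $x$. The substitution $x\mapsto1/x$ preserves the hypotheses and reverses the direction of monotonicity. So we may assume that $xh$ is nonincreasing.

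The limit $B_0(t)=\lim_{x\to b(t)}xB(t,x)$ exists, and it is bounded and semialgebraic. By Lemma~\ref{sa}$(iii)$,
\[
 \|x(B+E)-B_0\|\leq xh+\int_x^bh\lesssim(a/x)^\eta,\qquad x\geq3a .
\]
Put $f=r(B_0)/x$. If $a=0$, the system has constant coefficients in the variable $\log x$, and Lemma~\ref{ro}$(iv)$ applies. If $a>0$, apply Lemma~\ref{pc} in the variable $s=\log(x/a)$ to the part $x\geq3a$. On the part $x<3a$ the integrals of $\|B+E\|$ and of $|f|$ are bounded.
\end{proof}

\subsubsection*{\underline{Step 4:} Reduction to elementary systems}

\begin{lemma}\label{red}
Let $A$ be a family in $\fu(\Sigma)$ of size $n$, and let $\omega_0$ be a scale. After a partition of $\Omega$ and deletion of an exceptional set, there is on each piece a family $g$ of frame changes such that $g[A]$ is a direct sum of elementary families plus a negligible family. Moreover,
\[
 \|g\|\lesssim\kappa^{m_n},\qquad\text{where}\quad\kappa=1+\frac{\|A\|}{\omega_0},\quad m_n=\frac{n(n-1)}2 .
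\]
\end{lemma}

\begin{proof}
We use induction on $n$. For $n=1$ the family $A$ is elementary. Let $n\geq2$. Subtracting an imaginary scalar, we may assume $\tr A=0$.

\medskip\noindent\emph{(a) A norm adapted to the system.}
Put $A_0=I$ and $A_{j+1}=A_j'+A_jA$, so that solutions satisfy $y^{(j)}=A_jy$. By Lemma~\ref{sa}$(i)$ there is a scale $\omega_1\geq\omega_0$ with $\|A_j\|\lesssim(\|A\|+\omega_1)^j$ for $j\leq n$. Let $\mu=\mu(t,x)$ be the least number $\mu\geq\omega_1$ with
\[
 A_n^*A_n\leq\sum_{j<n}\mu^{2(n-j)}A_j^*A_j .
\]
The function $\mu$ is semialgebraic, and the term $j=0$ shows that $\mu\lesssim\|A\|+\omega_1$. Define
\[
 G=\Big(\sum_{j<n}\mu^{-2j}A_j^*A_j\Big)^{1/2},\qquad V_j=\mu^{-j}A_jG^{-1}\quad(0\leq j\leq n).
\]
Then $G\geq I$, $\|G\|\lesssim\kappa^{n-1}$, $\sum_{j<n}V_j^*V_j=I$ and $\|V_n\|\leq1$. By minimality of $\mu$, we have $\|V_n\|=1$ wherever $\mu>\omega_1$.

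From now on $\omega\geq\omega_1$ is a scale which we enlarge whenever Lemma~\ref{sa}$(i)$ is applied. Put $B=G[A]$. Differentiating $V_jG=\mu^{-j}A_j$ gives
\[
 V_jB=\mu V_{j+1}-V_j'-j\frac{\mu'}{\mu}V_j=\mu V_{j+1}+{\rm O}(\omega),\qquad j<n .
\]
Multiplying by $V_j^*$ and summing over $j$ gives the first of the following estimates, and iterating gives the second:
\begin{equation}\label{B}
 \|B\|\lesssim\mu+\omega,\qquad V_0B^n=\mu^nV_n+{\rm O}\big(\omega(\mu+\omega)^{n-1}\big).
\end{equation}

\medskip\noindent\emph{(b) Restoring the Hermitian form.}
Choose semialgebraically a unitary $U$ and a positive diagonal $\Lambda$ with
\[
 G^{-1}\Sigma G^{-1}=U^*\Lambda\Sigma\Lambda U .
\]
Then $\Lambda\leq I$, and $g_1=\Lambda UG$ lies in $U(\Sigma)$ with $\|g_1\|\lesssim\kappa^{n-1}$. We have
\[
 \tilde A:=g_1[A]=\Lambda\hat B\Lambda^{-1},\qquad
 \hat B=UBU^*+U'U^*+\Lambda'\Lambda^{-1}=UBU^*+{\rm O}(\omega),
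\]
where Lemma~\ref{sa}$(i)$ is applied to $U$ and to each diagonal entry of $\Lambda$. Since $\tilde A\in\fu(\Sigma)$, its entries satisfy $|\tilde A_{ij}|=|\tilde A_{ji}|$. Also $\tilde A_{ij}\tilde A_{ji}=\hat B_{ij}\hat B_{ji}$. Therefore
\[
 \|\tilde A\|\lesssim\mu+\omega .
\]
Moreover, $\tr\tilde A=(\det g_1)'/\det g_1={\rm O}(\omega)$.

On any set of the form $\{\mu\leq C\omega\}$ the family $\tilde A$ is elementary, and $g=g_1$ proves the lemma there. We discard such a set now, and again after each later enlargement of $\omega$. Thus we may always assume that $\omega/\mu$ is smaller than a prescribed constant.

By \eqref{B} we then have $\|\hat B\|\lesssim\mu$ and $\|\hat B^n\|\geq\mu^n/2$. By the Cayley--Hamilton theorem, $\|\hat B^n\|$ is at most $2^n\|\hat B\|^{n-1}$ times the spectral radius of $\hat B$. As $\tilde A$ is similar to $\hat B$, there is a constant $c>0$ such that $\tilde A$ has an eigenvalue of modulus at least $c\mu$.

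\medskip\noindent\emph{(c) Splitting.}
Consider the points $|\RE z|+i\IM z$, where $z$ runs through the spectrum of $\tilde A$. We partition $\Omega$ according to the diameter of this set.

\smallskip\noindent\textbf{Case 1: the diameter is at most $c\mu/4$.}
The mean of the eigenvalues is ${\rm O}(\omega)$, so all of them have $|\IM z|\leq c\mu/2$. Consequently one has $|\RE z|\geq c\mu/2$, and all have $|\RE z|\geq c\mu/4$. Lemma~\ref{la}$(ii)$ and semialgebraic choice give a bounded family $g_2$ of frame changes such that $g_2\tilde Ag_2^{-1}$ has hyperbolic form. The term $g_2'g_2^{-1}$ is negligible by Lemma~\ref{sa}$(ii)$. Take $g=g_2g_1$.

\smallskip\noindent\textbf{Case 2: the diameter exceeds $c\mu/4$.}
Now the spectrum consists of two nonempty symmetric parts at distance at least $c\mu/(4n)$. After a partition, Lemma~\ref{la}$(i)$ gives a bounded family $g_2$ of frame changes with
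\[
 g_2[\tilde A]=\Delta_0+E_0,\qquad\Delta_0=g_2\tilde Ag_2^{-1},\quad E_0=g_2'g_2^{-1}.
\]
Here $\Delta_0$ has two diagonal blocks, their spectra are at distance $\gtrsim\mu$, and $\|\Delta_0\|\lesssim\mu$. The family $E_0$ is negligible and $\|E_0\|\lesssim\omega$.

We claim that for every $k$ a further bounded frame change leads to $\Delta_k+E_k$, where both terms lie in $\fu(\Sigma)$, the matrix $\Delta_k=\Delta_0+{\rm O}(\omega)$ is block diagonal, and
\begin{equation}\label{Ek}
 \|E_k\|\lesssim(\omega/\mu)^k\|E_0\| .
\end{equation}
Assume this for some $k$. On block off-diagonal matrices, the map $X\mapsto\Delta_0X-X\Delta_0$ has norm $\lesssim\mu$ and eigenvalues of modulus $\gtrsim\mu$. So its inverse is ${\rm O}(1/\mu)$. Since $\omega/\mu$ is small, the same holds with $\Delta_k$ in place of $\Delta_0$. This map preserves the off-diagonal part of $\fu(\Sigma)$. Hence there is a family $X$ in $\fu(\Sigma)$ with
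\[
 \Delta_kX-X\Delta_k=E_k^{\rm off},\qquad\|X\|\lesssim\|E_k\|/\mu .
\]
The Cayley transform $h=(I-X/2)^{-1}(I+X/2)$ lies in $U(\Sigma)$ and is bounded. We have
\[
 h[\Delta_k+E_k]=\Delta_k+E_k^{\rm diag}
 +{\rm O}\big(\mu\|X\|^2+\|X\|\|E_k\|+\|X'\|\big).
\]
After enlarging $\omega$, the remainder is ${\rm O}(\|E_k\|\omega/\mu)$. This proves the claim, with $\Delta_{k+1}=\Delta_k+E_k^{\rm diag}$.

Take $k=2m_{n-1}$, and now fix $\omega$. Apply the induction hypothesis, with $\omega$ as the given scale, to the two blocks of $\Delta_k$. It yields a block diagonal frame change $g_3$ with $\|g_3\|\lesssim(\mu/\omega)^{m_{n-1}}$ such that $g_3[\Delta_k]$ has the required form. By \eqref{Ek}, $\|g_3E_kg_3^{-1}\|\lesssim\|E_0\|$, so this term is negligible. Finally $\mu/\omega\lesssim\kappa$. The product of all frame changes is therefore ${\rm O}(\kappa^{n-1+m_{n-1}})={\rm O}(\kappa^{m_n})$.
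\end{proof}

Let $A$ be any family in $\fu(\Sigma)$. On each piece write $g[A]=\bigoplus_jA_j+E$ as in Lemma~\ref{red}, and put $e=\|E\|$. By Lemma~\ref{el}, the two outer terms in \eqref{sand} agree, up to ${\rm O}(1)$, with the integral of one and the same family. Together with \eqref{gauge}, this gives a real family $f$ and an exceptional set $Z$ such that
\begin{equation}\label{main}
 \rot(A(t,\cdot);a,b)=\int_a^bf(t,x)\,dx+{\rm O}(1)
 \qquad\text{whenever }[a,b]\subseteq\Omega_t\setminus Z_t .
\end{equation}
The error is uniform in $t,a,b$.

\subsubsection*{\underline{Step 5:} Counting eigenvalues}

Put $n=\ell d$ and $\hat u=(u,u',\dots,u^{(\ell-1)})$. Integration by parts gives Lagrange's identity
\[
 (\hat v^*F\hat u)'=i\big(v^*L_tu-(L_tv)^*u\big)
\]
with a Hermitian family $F$. This matrix is block anti-triangular, with unimodular multiples of $a_\ell$ on the antidiagonal, and hence invertible. After a partition we can write $F=\Theta^*\Sigma\Theta$ with a family $\Theta$.

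In terms of $y=\Theta\hat u$, the equation $L_tu=\lambda u$ becomes $y'=A_\lambda y$, where $A_\lambda$ is semialgebraic and affine in $\lambda$. Lagrange's identity for two solutions with the same real $\lambda$ shows that $A_\lambda\in\fu(\Sigma)$. For two different values of $\lambda$ it then shows that
\[
 A_\lambda=i\Sigma(H+\lambda W),\qquad y^*Wy=\|u\|^2 .
\]
We apply \eqref{main} with the parameters $(t,\lambda)$. This gives $f(t,\lambda,x)$ and finite sets $Z_{t,\lambda}$. We include in $Z_{t,\lambda}$ all points deleted in the construction of $\Theta$, and we set $f=0$ on $Z_{t,\lambda}$.

Fix $t$ and $\alpha<\beta$. We pass to compact intervals by Glazman's decomposition method, cf.\ \cite{G}. For open $J\subseteq\Omega_t$, let $\nu(J)$ be the number of negative squares of the form
\[
 \big\|\big(L_t-\tfrac{\alpha+\beta}2\big)u\big\|^2-\big(\tfrac{\beta-\alpha}2\big)^2\|u\|^2,
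 \qquad u\in C_c^\infty(J;\C^d).
\]
The function $\nu$ is additive over disjoint open sets and continuous along increasing unions. If $J$ has $k$ components and $T$ is any realisation of $L_t$ on $J$, then
\begin{equation}\label{nu}
 \nu(J)\leq N_T(\alpha,\beta)\leq\nu(J)+kn .
\end{equation}
Indeed, by the spectral theorem $N_T(\alpha,\beta)$ is the number of negative squares of the same form on the domain of $T$. The form is continuous in the graph norm. The closure of the test functions in this norm has codimension equal to the deficiency index, which is at most $kn$.

Remove from $\Omega_t$ the sets $Z_{t,\alpha}$ and $Z_{t,\beta}$, and boundedly many further points, so that
\[
 w=f(t,\beta,\cdot)-f(t,\alpha,\cdot)
\]
is continuous and of constant sign on each component of the remaining set $J$. The number of components is bounded independently of $t,\alpha,\beta$.

Let $[a,b]\subseteq J$. The boundary condition $y(b)=y(a)$ defines a realisation on $(a,b)$ with discrete spectrum. By \eqref{ker}, the multiplicity of $\lambda$ as an eigenvalue is $\dim\ker(\mathcal U(Y_\lambda(b))-I)$. The integral in \eqref{dY} is positive definite, because a nontrivial solution has $u\not\equiv0$. So by \eqref{dU} the $n$ eigenphases of $\mathcal U(Y_\lambda(b))$, chosen analytic in $\lambda$, are strictly increasing.

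Each phase passes through $2\pi\mathbb Z$ a number of times which differs by at most one from its increment divided by $2\pi$. Summing over the phases, and using \eqref{nu} and \eqref{main}, we get
\[
 \nu((a,b))=\rot(A_\beta;a,b)-\rot(A_\alpha;a,b)+{\rm O}(1)=\int_a^bw\,dx+{\rm O}(1).
\]
Since $\nu\geq0$ and $w$ has constant sign on $[a,b]$, we may replace $w$ by $|w|$. Now exhaust each component of $J$ and add the results. This gives $\nu(J)=\int_J|w|+{\rm O}(1)$, where the two sides may be infinite simultaneously.

The set $\Omega_t\setminus J$ is finite, so every realisation on $\Omega_t$ is also a realisation on $J$. Another application of \eqref{nu} finishes the proof.\qed

\section{Proof of Theorem 2}

By a \emph{Puiseux function} we mean a function which, for large $t$, is a convergent series $\sum_{j\leq j_0}c_jt^{j/k}$. We replace $k$ by a multiple whenever necessary.

\subsubsection*{\underline{Step 1:} Integrals of semialgebraic functions}

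Let $w(t,x)\geq0$ be semialgebraic, and integrable in $x$ for all large $t\in\R$. We show that
\begin{equation}\label{int}
 \int w(t,x)\,dx=\varphi(t)+\psi(t)\log t
\end{equation}
with Puiseux functions $\varphi,\psi$. This is the simplest instance of the integration method of \cite{CLR}. We give the argument because we need that the logarithm appears only to the first power.

For one parameter $t\to\infty$, the preparation theorem of \cite{LR} says the following. Apart from finitely many graphs, the domain of $w$ is a finite disjoint union of cells
\[
 0\leq a(t)<y<b(t)\leq\infty,\qquad y=\pm(x-\theta(t)),
\]
on each of which
\[
 w=c(t)\,y^{q}\,V\big(t^{-1/k},(a/y)^{1/k},(y/b)^{1/k}\big).
\]
Here $q\in\mathbb Q$, the functions $\theta,a,c$ are Puiseux, and $b$ is Puiseux or identically $\infty$. The function $V$ is real analytic near the closure of the set of its arguments.

If $b/a$ is bounded, substitute $y=as$. Up to a Puiseux factor, the integrand becomes analytic in $(t^{-1/k},s)$, including at $t^{-1/k}=0$. The limits of integration are analytic in $t^{-1/k}$. So the integral is a Puiseux function.

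Otherwise the origin lies in the closure of the set of arguments of $V$. Fix a large constant $C$. The ranges $a<y<Ca$ and $b/C<y<b$, when present, are treated as before. On $Ca<y<b/C$ we expand $V$ at the origin:
\[
 w=c(t)\sum_{i,j\geq0}v_{ij}(t^{-1/k})\,y^q(a/y)^{i/k}(y/b)^{j/k}.
\]
Put $\varepsilon_{ij}=q+1+(j-i)/k$. The nonzero values of $\varepsilon_{ij}$ are bounded away from zero. Hence the terms with $\varepsilon_{ij}\neq0$ have a primitive which is $c(t)y^{q+1}$ times a convergent power series in the same three arguments. Its values at $y=Ca$ and at $y=b/C$ are Puiseux functions.

The terms with $\varepsilon_{ij}=0$ add up to a Puiseux function divided by $y$. They contribute this function times $\log(b/(C^2a))$. That logarithm is a rational multiple of $\log t$ plus a Puiseux function.

If $a=0$ or $b=\infty$, the corresponding argument of $V$ vanishes. Integrability then forces $\varepsilon_{ij}>0$, respectively $\varepsilon_{ij}<0$, for all nonzero terms, and this endpoint contributes nothing. This proves \eqref{int}.

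\subsubsection*{\underline{Step 2:} Conclusion}

Take $f$ from Theorem~\ref{T1}, and put $w(t,x)=|f(t,\beta(t),x)-f(t,\alpha(t),x)|$. By that theorem and the hypothesis, $w(t,\cdot)$ is integrable for large $t$, and
\[
 N_{T_t}(\alpha(t),\beta(t))=\varphi(t)+\psi(t)\log t+{\rm O}(1).
\]
The terms of $\varphi$ and $\psi$ with negative exponents contribute ${\rm o}(1)$. The remaining terms form the polynomials $P$ and $Q$.

For a constant family and the interval $(\alpha,t)$ this is $(i)$. Note that $f$ does not depend on the realisation.

For $(ii)$ use the interval $(-t,t)$. A fixed compact subinterval of $J$ contains $\gtrsim1/\delta$ disjoint intervals of length $\delta$. Each of them supports a test function $u\neq0$ with $\|Lu\|\lesssim\delta^{-\ell}\|u\|$. By \eqref{nu}, this gives $N_T(-\lambda,\lambda)\gtrsim\lambda^{1/\ell}$ for large $\lambda$. So the leading term of the expansion has a positive coefficient and an exponent $\rho\geq1/\ell$.\qed

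\begin{remark}\label{R}
The region in Theorem~\ref{T1} cannot be replaced by the classical one, even when the leading coefficient is constant. Consider
\[
 L=(D-x^4)^4+x^2=e^{ix^5/5}(D^4+x^2)e^{-ix^5/5}.
\]
This operator is positive and has discrete spectrum. Its Weyl symbol is
\[
 p(x,\xi)=(\xi-x^4)^4+12x^2(\xi-x^4)+x^2 .
\]
The symbol is negative whenever $-2\leq\xi-x^4\leq-1$ and $|x|\geq2$. Hence the area of $\{-\lambda<p<0\}$ tends to infinity with $\lambda$, although there are no negative eigenvalues.
\end{remark}

{\small
\begin{thebibliography}{99}
\bibitem{A} F.V.~Atkinson, \emph{Discrete and Continuous Boundary Problems}, Academic Press, 1964.
\bibitem{AF} F.V.~Atkinson, C.T.~Fulton, Asymptotic formulae for eigenvalues of limit circle problems on a half line, \emph{Ann.\ Mat.\ Pura Appl.} 135 (1983).
\bibitem{BM} M.A.~Barkatou, S.S.~Maddah, Formal solutions of singularly perturbed linear differential systems, arXiv:1503.09075.
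\bibitem{BK} M.V.~Berry, J.P.~Keating, $H=xp$ and the Riemann zeros, in: \emph{Supersymmetry and Trace Formulae}, Plenum, 1999.
\bibitem{BBR} P.~Boggiatto, E.~Buzano, L.~Rodino, \emph{Global Hypoellipticity and Spectral Theory}, Akademie Verlag, 1996.
\bibitem{BL} M.~Boyarchenko, S.~Levendorski, Beyond the classical Weyl and Colin de Verdi\`ere's formulas for Schr\"odinger operators with polynomial magnetic and electric fields, \emph{Ann.\ Inst.\ Fourier} 56 (2006).
\bibitem{C} K.M.~Case, Singular potentials, \emph{Phys.\ Rev.} 80 (1950).
\bibitem{CLR} G.~Comte, J.-M.~Lion, J.-P.~Rolin, Nature log-analytique du volume des sous-analytiques, \emph{Illinois J.\ Math.} 44 (2000).
\bibitem{CM} A.~Connes, H.~Moscovici, The UV prolate spectrum matches the zeros of zeta, \emph{Proc.\ Natl.\ Acad.\ Sci.\ USA} 119 (2022).
\bibitem{D} L.~van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.
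\bibitem{F} C.~Fefferman, The uncertainty principle, \emph{Bull.\ Amer.\ Math.\ Soc.} 9 (1983).
\bibitem{FSBL} F.~Fischer, H.~Schulz-Baldes, D.~Burgarth, D.~Lonigro, When is a bosonic operator a Hamiltonian?, arXiv:2610.33545.
\bibitem{GL} I.M.~Gel'fand, V.B.~Lidski\u{\i}, On the structure of the regions of stability of linear canonical systems of differential equations with periodic coefficients, \emph{Uspekhi Mat.\ Nauk} 10 (1955).
\bibitem{GeL} R.~G\'erard, A.H.M.~Levelt, Invariants mesurant l'irr\'egularit\'e en un point singulier des syst\`emes d'\'equations diff\'erentielles lin\'eaires, \emph{Ann.\ Inst.\ Fourier} 23 (1973).
\bibitem{G} I.M.~Glazman, \emph{Direct Methods of Qualitative Spectral Analysis of Singular Differential Operators}, Israel Program for Scientific Translations, 1965.
\bibitem{HR} B.~Helffer, D.~Robert, Asymptotique des niveaux d'\'energie pour des hamiltoniens \`a un degr\'e de libert\'e, \emph{Duke Math.\ J.} 49 (1982).
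\bibitem{IS} M.~Iwano, Y.~Sibuya, Reduction of the order of a linear ordinary differential equation containing a small parameter, \emph{K\=odai Math.\ Sem.\ Rep.} 15 (1963).
\bibitem{K} K.S.~Kedlaya, Good formal structures for flat meromorphic connections, I: Surfaces, \emph{Duke Math.\ J.} 154 (2010).
\bibitem{KS} A.G.~Kostyuchenko, I.S.~Sargsyan, \emph{Distribution of Eigenvalues: Selfadjoint Ordinary Differential Operators} (Russian), Nauka, 1979.
\bibitem{LR} J.-M.~Lion, J.-P.~Rolin, Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles, \emph{Ann.\ Inst.\ Fourier} 47 (1997).
\bibitem{S} A.~Selberg, Contributions to the theory of the Riemann zeta-function, \emph{Arch.\ Math.\ Naturvid.} 48 (1946).
\bibitem{TWW} K.~Taira, M.~Willems, M.~Wrochna, Large eigenvalues of the Connes--Moscovici operator, arXiv:2609.32639.
\bibitem{W} W.~Wasow, \emph{Asymptotic Expansions for Ordinary Differential Equations}, Interscience, 1965.
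\end{thebibliography}}

\end{document}
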